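# A POLYNOMIAL TIME ALGORITHM FOR COMPACT SUBSETS AND MAXIMUM BISECTIONS IN EUCLIDEAN SPACE

Claude

*Autonomous unpublished manuscript*

ABSTRACT. We study the *Compact Subset Problem* of choosing $k$ out of $n$ weighted points in real $d$-space so as to minimize the sum of their weights and their pairwise Euclidean distances. Its special cases include the minimum average distance subset, maximum bisection, and maximum cut with parts of prescribed sizes. We prove that when $d$ is fixed, every instance has only polynomially many optimal solutions, and all of them can be found with $n^{O(1)}$ real operations. The exponent depends on $d$ alone, and the bound is independent of $k$, the weights and the spread of the points. This settles the Euclidean maximization cases of a question of Karpinski, Lingas and Sledneu.

## 1. Introduction

The *Compact Subset Problem* asks for $k$ points of a given set $P\subset\mathbb R^d$ which are cheap and close to one another. Each of the $n$ points has a real weight $w(x)$, and the cost of $S\subseteq P$ is
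$$F(S)=\sum_{x\in S}w(x)+\sum_{\{x,y\}\subseteq S}|x-y| .$$
With zero weights one minimizes the average distance within $S$, an objective used in facility location and processor allocation [1, 9]. With other weights one maximizes the total distance between the two parts of a partition of prescribed shape $(k,n-k)$.

Most earlier work concerns approximation. The minimum average distance can be approximated within a factor of $2$ in any metric [9], and admits an approximation scheme for the $\ell_1$ norm in fixed dimension [1]. There are also approximation schemes for metric cuts, bisections and min-sum clustering [2, 3, 6, 8]. Karpinski, Lingas and Sledneu [7] solved the partition problems exactly on the line and in trees, and asked whether they are polynomial or hard in dimension greater than one.

If distances are *squared*, then $-F$ is a convex function of a sum of vectors of fixed dimension. Exchanging two points shows that an optimal partition is separable, and separable partitions can be enumerated [4, 5]. For the distances themselves, $-F$ is still convex in a sum of vectors, but these vectors lie in a Hilbert space of unbounded dimension. We use exchanges of whole groups of points to show that few solutions can be optimal nonetheless (see Section 4 for the full statements):

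- **Theorem 4.2:** For fixed $d$, any Compact Subset Problem has $n^{O(1)}$ optimal solutions.

The proof also covers the nearly optimal solutions by polynomially many small classes, at every tolerance. By following these classes as the tolerance decreases we obtain our algorithm:

- **Theorem 4.3:** For fixed $d$, all optimal solutions can be found with $n^{O(1)}$ real operations.

- **Corollary 4.4:** The same holds for minimum average distance subsets, maximum bisections, and maximum cuts under arbitrary restrictions on the sizes of the parts.

Real operations include square roots. On a Turing machine we compute in polynomial time a list containing all optimal solutions. Choosing the best member of the list then requires comparing sums of square roots. Our exponents are very large, and we do not treat minimum bisection or partitions into more than two parts.

Section 2 states the problem, gives examples and fixes notation. Section 3 contains the lemmas, first those for counting and then those for refining an approximate solution. The theorems are proved in Section 4.

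## 2. Compact Subset Problems and Exchanges

Fix $d\ge2$; the line may be regarded as part of the plane. Constants, including those in $O(\cdot)$, depend only on $d$. The closed ball with center $c$ and radius $r$ is $B(c,r)$.

**Compact Subset Problem.** Given a set $P$ of $n$ points in $\mathbb R^d$, weights $w:P\to\mathbb R$ and an integer $0<k<n$, find a $k$-subset of $P$ which minimizes $F$.

The $k$-subsets will be called *solutions*, and the least cost is $F^*$. For $\tau>0$, a solution $S$ is *$\tau$-optimal* if $F(S)\le F^*+\tau$.

**Example 2.1. Cuts and Bisections.** Let $w(x)=-\frac12\sum_{y\in P}|x-y|$. Then $-2F(S)=\sum_{x\in S,\,y\notin S}|x-y|$, so the optimal solutions are the maximum cuts of shape $(k,n-k)$. They also minimize the total distance within the two parts, which is the objective of min-sum 2-clustering.

**Example 2.2. Simplex.** If $P$ is the vertex set of a regular simplex and $w=0$, all $\binom nk$ solutions are optimal. Thus a polynomial bound on their number needs a restriction on the dimension.

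A *measure* is a finitely supported real function $\mu$ on $\mathbb R^d$. We identify points and finite sets with their indicator functions. Put $|\mu|=\sum_x|\mu(x)|$, and $f(\mu)=\sum_x f(x)\mu(x)$ for a function $f$. A measure is *balanced* if its values sum to zero. Let
$$\psi_\mu(x)=\sum_y\mu(y)|x-y|,\qquad \varphi_S=w+\psi_S .$$
Note that $\psi_\mu$ is $|\mu|$-Lipschitz. For a center $c$ define
$$K(x,y)=|x-c|+|y-c|-|x-y|,\qquad \langle\mu,\nu\rangle=\sum_{x,y}K(x,y)\mu(x)\nu(y).$$
By Schoenberg's theorem [11] this form is positive semidefinite, and we write $\|\mu\|^2=\langle\mu,\mu\rangle$. If $\nu$ is balanced then $\langle x,\nu\rangle=\psi_\nu(c)-\psi_\nu(x)$, and $\|\nu\|^2=-\psi_\nu(\nu)$ does not depend on $c$. The kernel $K$ is $2$-Lipschitz in each variable and satisfies
$$0\le K(x,y)\le2\min(|x-c|,|y-c|).$$
Fix a partition of the directions into $\kappa=O(1)$ sets of angular diameter at most $60^\circ$. It divides $\mathbb R^d\setminus\{c\}$ into $\kappa$ *cones* at $c$. If $x,y$ lie in the same cone then $K(x,y)\ge\min(|x-c|,|y-c|)$.

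An *exchange* at a solution $S$ is a measure $\mu=X-Y$ with $X\subseteq P\setminus S$, $Y\subseteq S$ and $|X|=|Y|$. Expanding $F$ gives
$$F(S+\mu)-F(S)=\varphi_S(\mu)-\tfrac12\|\mu\|^2. \tag{1}$$
Hence every exchange at a $\tau$-optimal solution satisfies
$$\varphi_S(\mu)\ge\tfrac12\|\mu\|^2-\tau\ge-\tau. \tag{2}$$
If $X$ and $Y$ have $m$ points each, have diameters at most $\ell$, and are at distance at least $2\ell$, then
$$\tfrac12\|X-Y\|^2\ge m^2\ell. \tag{3}$$

## 3. Preparation

Let $S$ be $\tau$-optimal. A point $z\in P$ is an *anchor* of $S$ if the function $g_S=\varphi_S-\varphi_S(z)$ satisfies
$$\sum_{x\in S}\max(g_S(x),0)+\sum_{x\in P\setminus S}\max(-g_S(x),0)\le\tau. \tag{4}$$
Our first lemma is an approximate form of the separation by exchange in [4].

**Lemma 3.1.** *Every $\tau$-optimal solution has an anchor.*

*Proof.* Sort $P$ by increasing $\varphi_S$. Let $S^\circ$ consist of the first $k$ points and let $z$ be the $k$th. The left side of (4) equals $-\varphi_S(S^\circ-S)$, which is at most $\tau$ by (2). □

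Through Lemma 3.6 we fix $\tau$ and $z$, and a *family* is a nonempty set of $\tau$-optimal solutions with anchor $z$. It has *width at most $M$* if $|S\triangle S'|\le M$ for all members $S,S'$. With center $z$ we have
$$g_{S'}(x)-g_S(x)=\langle x,S-S'\rangle,\qquad |g_{S'}(x)-g_S(x)|\le M|x-z|. \tag{5}$$

The next lemma is an uncrossing argument. A reserve of points on which $g_S$ is small allows us to test additions and deletions separately.

**Lemma 3.2.** *Let $S,S'$ belong to a family of width at most $M$, and let $M^2r\ge\tau$. Let $X$ and $Y$ be the parts of $S'\setminus S$ and $S\setminus S'$ outside $B(c,r)$. Suppose that some $U\subseteq P\cap B(c,r)$ satisfies*
$$|U\cap S|\ge|X|,\qquad |U\setminus S|\ge|Y|,\qquad \sum_{x\in U}|g_S(x)|\le LM^2r .$$
*Then for each cone $\Gamma$ at $c$ and each $\rho\ge r$, one of $X,Y$ has at most $M\sqrt{(L+7)r/\rho}$ points in $\Gamma\setminus B(c,\rho)$.*

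*Proof.* Use center $c$. Choose $U_1\subseteq U\cap S$ and $U_2\subseteq U\setminus S$ with $|U_1|=|X|$ and $|U_2|=|Y|$. We have $\frac12\|X-U_1\|^2\ge\frac12\|X\|^2-2r|X|^2$, and likewise for $U_2-Y$. Adding (2) for these two exchanges gives
$$g_S(X-Y)\ge\tfrac12\|X\|^2+\tfrac12\|Y\|^2-(L+2)M^2r-2\tau .$$
Now write $S'-S=X-Y+\eta$ with $\eta$ supported in $B(c,r)$. By (4), $g_S(\eta)\ge-\tau$. Since $F(S')\le F(S)+\tau$, equation (1) gives
$$g_S(X-Y)\le\tfrac12\|X-Y\|^2+M^2r+2\tau .$$
Therefore $\langle X,Y\rangle\le(L+7)M^2r$. All terms of $\langle X,Y\rangle$ are nonnegative, and each pair in $\Gamma\setminus B(c,\rho)$ contributes at least $\rho$. □

We next show that a family can vary substantially in only boundedly many separated shells around its anchor. This is what makes our bounds independent of the spread.

**Lemma 3.3.** *Consider a family of width at most $M$ and shells $W_j=\{x: a_j\le|x-z|\le b_j\}$, $j=1,\dots,q$, with $a_1\ge\tau/M^2$ and $a_{j+1}\ge2b_j$. Suppose that for each $j$ some two members differ in at least $M/16$ points of $W_j$. Then $q=O(1)$.*

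*Proof.* Take $z=0$ as center. Put $\beta=1/(64\kappa)$, $\gamma=\beta/100$ and $h=\lceil2/\gamma\rceil+5$, and let $N$ be a sufficiently large constant. We assume that $q$ is large in terms of these and derive a contradiction.

Fix a member $R$. For each $j$ there are a member $S_j$ and a set $T_j\subseteq W_j$ of at least $\beta M$ points in one cone, contained either in $S_j\setminus R$ or in $R\setminus S_j$. Pass to a subsequence on which the cone and the alternative are constant. Replacing solutions by their complements and $w$ by $-w-\psi_P$ changes $F$ by a constant, negates each $\varphi_S$, and preserves anchors. So we may assume $T_j\subseteq S_j\setminus R$.

Pass to a further subsequence with $a_{j+1}>N^2b_j$. Put $t_j=Nb_j$ and $A(i,j)=\{y:t_i<|y|\le t_j\}$. For $i<j$, each $x\in W_j$ satisfies $Nt_i<|x|\le t_j/N$. The vectors
$$v(i,j)=\sum_{|y|>t_i}(S_j-R)(y)\,\bigl(1,\,y/|y|\bigr)$$
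lie in a ball of radius $2M$, which we partition into $O(1)$ cells of diameter at most $\gamma M$. Color a pair $i<j$ by the cell of $v(i,j)$ and by whether
$$|(R\setminus S_j)\cap A(i,j)|>\gamma M. \tag{6}$$
Color a triple $i<j<l$ by the truth values of
$$|(S_l\triangle R)\cap A(i,j)|\le\gamma M,\qquad |(S_i\triangle R)\cap A(j,l)|\le\gamma M. \tag{7}$$
By Ramsey's theorem there are $h$ indices, renumbered $1,\dots,h$, on which both colorings are constant. Both inequalities (7) then hold, since otherwise $S_h$ or $S_1$ would differ from $R$ in more than $(h-2)\gamma M>M$ points.

Now let $i=h-3$ and $j=h-2$, and put
$$t=t_i,\qquad S=S_j,\qquad S'=S_h,\qquad T=T_j\setminus S',\qquad T'=T_h\setminus S.$$
By (7), $T$ and $T'$ have at least $\beta M/2$ points each. They lie in the same cone, outside $B(0,Nt)$. Let
$$Z=\bigcup_{l=2}^{i}\,(S_l\triangle R)\cap A(l-1,l)\subseteq B(0,t).$$
A point $x$ of the $l$th term lies in exactly one of $S_l,R$. By (5), $|g_S(x)|$ is therefore at most $Mt$ plus the contributions of $x$ to (4) for $S_l$ and for $R$. Hence
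$$\sum_{x\in Z}|g_S(x)|\le hM^2t+2h\tau\le3hM^2t .$$
As $Z$ contains $T_2,\dots,T_i$, it has at least $2M$ points outside $R$, and so at least $M$ points outside $S$.

Suppose first that (6) holds for all pairs. Then $Z$ also has at least $2M$ points in $R$, and so at least $M$ points in $S$. Lemma 3.2 with $U=Z$, $r=t$ and $\rho=Nt$ gives $\beta/2\le\sqrt{(3h+7)/N}$, which is false for large $N$.

Suppose next that (6) fails for all pairs. Put $\nu=S-S'$, and choose $U\subseteq Z\setminus S$ with $|U|=|T|$. Apply (2) to the exchange $U-T$ at $S$, and note that $g_{S'}(T)\ge-\tau$ by (4). By (5),
$$\langle T,\nu\rangle=g_{S'}(T)-g_S(T)\ge\tfrac12\|T\|^2-(3h+4)M^2t. \tag{8}$$

For an upper bound, let $K^\infty(x,y)=|x|+x\cdot y/|y|$. The difference
$$K^\infty(x,y)-K(x,y)=|x-y|-\bigl(|y|-x\cdot y/|y|\bigr)$$
lies in $[0,2|x|]$, and is at most $|x|^2/|y|$ when $|y|\ge2|x|$. For $x\in T$ write
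$$\langle x,\nu\rangle=\sum_{|y|\le t}\nu(y)K(x,y)+\sum_{|y|>t}\nu(y)K^\infty(x,y)-\sum_{|y|>t}\nu(y)(K^\infty-K)(x,y).$$
The first sum is at most $2Mt\le2M|x|/N$. The second equals $(|x|,x)\cdot(v(i,j)-v(i,h))$ and is at most $2\gamma M|x|$. In the third we discard the points of $S\setminus S'$ outside $T$, which can only increase the right side. By (7) and the failure of (6), at most $2\gamma M$ points of $S'\setminus S$ lie in $A(i,j)$. Its other points in the third sum have $|y|\ge N|x|$. Thus
$$\langle x,\nu\rangle\le-\sum_{y\in T}(K^\infty-K)(x,y)+(6\gamma+3/N)M|x| .$$
Put $\sigma=\sum_{x\in T}|x|$ and $Q=\sum_{x,y\in T}K^\infty(x,y)$. Summing over $x\in T$ and using (8), we get
$$Q-\tfrac12\|T\|^2\le(6\gamma+3/N)M\sigma+(3h+4)M^2t .$$
We have $Q\ge\|T\|^2$, and $Q\ge|T|\sigma$ because $T$ lies in a cone. So the left side is at least $\beta M\sigma/4$. Since $\sigma\ge\beta MNt/2$, it follows that
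$$\frac\beta4\le6\gamma+\frac3N+\frac{2(3h+4)}{\beta N},$$
which is again false for large $N$. □

**Definition 3.4.** A triple $(M,c,r)$ with $1\le M\le n$ and $M^2r\ge\tau$ is a *frame* for a family if the following hold.

- (a) The family has width at most $M$.
- (b) Any two members differ in at most $M/8$ points outside $B(c,r)$.
- (c) Either $P\subseteq B(c,r)$, or each member $S$ has a set $U\subseteq P\cap B(c,r)$ with $|U\cap S|\ge M/8$, $|U\setminus S|\ge M/8$ and $\sum_{x\in U}|g_S(x)|\le4M^2r$.

By Lemma 3.2, any two members of a framed family satisfy
$$\min\bigl(|(S'\setminus S)\cap\Omega|,\ |(S\setminus S')\cap\Omega|\bigr)\le M\sqrt{11r/\rho} \tag{9}$$
for $\Omega=\Gamma\setminus B(c,\rho)$, where $\Gamma$ is a cone at $c$ and $\rho\ge r$. Moreover
$$|c-z|\le6M^2r. \tag{10}$$
This is clear if $P\subseteq B(c,r)$. Otherwise exchange $z$ with a point $x\in U$ on the other side of the partition. Then (2) gives $|x-z|\le|g_S(x)|+\tau\le5M^2r$.

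To *split* a family on a region $\Omega$ with precision $\delta$ is to group its members by the value of $\lfloor|S\cap\Omega|/\delta\rfloor$. If any two members differ in $O(\delta)$ points of $\Omega$, there are $O(1)$ groups. Within a group, the numbers of points of $S'\setminus S$ and of $S\setminus S'$ in $\Omega$ differ by less than $\delta$.

**Lemma 3.5.** *There are constants $a\ge4$ and $C_0$ with the following property. A family with frame $(M,c,r)$, where $M\ge2$ and $M^2r>C_0\tau$, can be partitioned into $O(1)$ families, each having a frame of one of two kinds:*

*(i) $(M/2,c,ar)$;*

*(ii) $(M,c',r')$ with $r'\le r/(10a)$ and $|c'-c|\le2ar$. Here, unless $M^2r'=\tau$, some two members of the original family differ in at least $M/16$ points $x$ with $r'\le|x-z|\le|c-z|+ar$.*

*Proof.* Choose $a$ with $\sqrt{11/a}\le1/(128\kappa)$. Split on $\Gamma\setminus B(c,ar)$ for each cone $\Gamma$, with precision $M/(128\kappa)$. By (9), two members of a group now differ in at most $M/32$ points outside $B(c,ar)$.

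Put $r_1=r/(10a)$ and $\ell=r_1/4$. Partition $B(c,ar)$ into $q=O(1)$ *coarse* cells of diameter at most $\ell$. Refine these into a total of $q'=O(1)$ *fine* cells of diameter at most $\ell'=\ell/(256q)$. Split on each fine cell with precision $M/(32q')$, and let $\mathcal G$ be one of the $O(1)$ resulting groups.

For $S,S'\in\mathcal G$, match points of $S'\setminus S$ to points of $S\setminus S'$ within fine cells, leaving at most $M/32$ of these points in $B(c,ar)$ unmatched. Put $m=\lceil M/(64q)\rceil$. Call a coarse cell *rich* for $S$ if it contains at least $m$ matched pairs for some $S'\in\mathcal G$. Then for every $S'\in\mathcal G$, all but at most $3M/32$ points of $S\triangle S'$ lie in cells rich for $S$.

We claim that two cells rich for $S$ are at distance less than $2\ell$. Let $X_e-Y_e$, $e=1,2$, be exchanges at $S$ formed by $m$ matched pairs in the two cells. The negative of each is an exchange at the corresponding $S'$, and $\varphi_S-\varphi_{S'}$ is $M$-Lipschitz. So (2) gives
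$$\varphi_S(X_e-Y_e)\le\tau+mM\ell'\le\tau+m^2\ell/4 .$$
If the claim failed, (2) and (3) would show that $\varphi_S(X_1-Y_2)$ and $\varphi_S(X_2-Y_1)$ are both at least $m^2\ell-\tau$. Adding, we would get $\frac32m^2\ell\le4\tau$. This is impossible for large $C_0$, since $m^2\ell$ is at least a positive constant times $M^2r$. We also take $C_0\ge10a$.

Call $S\in\mathcal G$ *far* if $|S\triangle S'|>M/2$ for some $S'\in\mathcal G$. The members which are not far have frame $(M/2,c,ar)$, with the same sets $U$ as before.

Let $\rho\ge\tau/M^2$ be least such that any two members of $\mathcal G$ differ in at most $M/8$ points outside $B(z,\rho)$. If $\rho\le r_1$, assign the ball $B(c',r')=B(z,\rho)$ to all far members. Otherwise choose a rich cell for each far member and group the members by this cell. Assign them $B(c',r')$, where $r'=r_1$ and $c'$ is a fixed point of the cell. By the claim, this ball contains all their rich cells. In both cases a far member differs from every member of $\mathcal G$ in at most $M/8$ points outside its ball. This gives (b).

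For (c), let $S$ be far and let $S'\in\mathcal G$ satisfy $|S\triangle S'|>M/2$. Each of $S'\setminus S$ and $S\setminus S'$ has more than $M/8$ points in $B(c',r')$. Choose subsets $X,Y$ of these of size $\lceil M/8\rceil\le M/2$. As above, $\varphi_S(X-Y)\le\tau+M^2r'$. By (4),
$$\sum_{x\in X\cup Y}|g_S(x)|\le3\tau+M^2r'\le4M^2r' .$$
Some point of $X$ lies in $B(c,ar)$, so $|c'-c|\le2ar$.

Finally, suppose $r'>\tau/M^2$. Since $\rho\ge r'$, the minimality of $\rho$ gives two members of $\mathcal G$ which differ in more than $M/8$ points at distance at least $r'$ from $z$. All but at most $M/32$ of these points lie in $B(c,ar)$. □

A measure $\nu$ will be called *$s$-thin about $c$* if
$$\sum_{|x-c|>\rho}|\nu(x)|\le\sqrt{s/\rho}\qquad\text{for all }\rho>0 .$$
If such a measure is integer valued, it is supported in $B(c,4s)$.

**Lemma 3.6.** *A family with frame $(M,c,r)$, where $M^2r\le C_0\tau$, can be partitioned into $n^{O(1)}$ classes within which all differences $S'-S$ are $O(\tau)$-thin about $c$.*

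*Proof.* Put $m_j=2^{-j}M$. We arrange that after round $j$, two members of a class differ in at most $8\kappa m_j$ points outside $B(c,4^jr)$. This holds for $j=0$. In round $j\ge1$, split each class on the $\kappa$ regions $\Gamma\setminus B(c,4^jr)$ with precision $m_j$. By the previous round this creates $O(1)$ groups. By (9), two members of a group differ in at most $(2\sqrt{11}+1)m_j\le8m_j$ points of each region.

After $O(\log n)$ rounds we have $8\kappa m_j<1$, and we stop. For every $\rho>0$, two members of a class then differ in at most $16\kappa M\sqrt{r/\rho}$ points outside $B(c,\rho)$. □

The remaining lemmas serve the algorithm. It compares solutions by the seminorm
$$H(\nu)=\max_{x\ne y\in P}\frac{|\psi_\nu(x)-\psi_\nu(y)|}{\sqrt{|x-y|}} .$$

**Lemma 3.7.** *(i) If $\nu$ is balanced and $s$-thin about some point, then $H(\nu)\le4\sqrt s$.*

*(ii) If $S,S'$ are $s$-optimal and $H(S'-S)^2\le s$, then $S'-S$ is $O(s)$-thin about a point of $P$.*

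*Proof.* (i) Let $\nu$ be $s$-thin about $c$, and put $t=|x-y|$. With center $c$ we have $|K(x,u)-K(y,u)|\le2\min(t,|u-c|)$. Hence
$$|\psi_\nu(x)-\psi_\nu(y)|\le2\int_0^t\sqrt{s/\rho}\,d\rho=4\sqrt{st}.$$

(ii) Put $X=S'\setminus S$ and $Y=S\setminus S'$. Partition a ball of radius $R$ into $O(1)$ cells of diameter at most $R/16$. Call a cell *$X$-heavy* if it contains at least $m=\lceil13\sqrt{s/R}\,\rceil$ points of $X$, and define *$Y$-heavy* likewise.

An $X$-heavy cell and a $Y$-heavy cell are at distance less than $R/8$. Otherwise, let $\mu$ be an exchange at $S$ formed by $m$ of these points from each. Adding (2) for $\mu$ at $S$ and for $-\mu$ at $S'$, and using (3), we get
$$m^2R/8-2s\le-\psi_{S'-S}(\mu)\le m\sqrt{2Rs},$$
contrary to the choice of $m$. So if heavy cells of both kinds exist, they all lie within distance $R/2$ of any point of $X$ in an $X$-heavy cell.

Start with a ball $B_0\supseteq P$ of radius $R_0$ centered in $P$. As long as $B_j$ has heavy cells of both kinds, let $B_{j+1}$ be the ball of radius $R_{j+1}=R_j/2$ just described. Summing a geometric series shows that $X\cup Y$ has $O(\sqrt{s/R_j})$ points outside $B_j$. The process ends, at the latest when $m>n$. At the last ball $B_l$, one of $X,Y$ has $O(\sqrt{s/R_l})$ points in all, and so does the other because $|X|=|Y|$. The center $c$ of $B_l$ satisfies $B_j\subseteq B(c,3R_j)$ for all $j\le l$. So $S'-S$ is $O(s)$-thin about $c$. □

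The next lemma is a stratified version of Maurey's sampling argument [10]. It will be important that the exponent $d/(d+1)$ is below $1$.

**Lemma 3.8.** *Let $0<\theta\le\frac12$ and $m,r>0$. One can list $\exp O(\theta^{-d/(d+1)}\log\frac1\theta)$ measures $\lambda$ on $B(c,r)$, with $|\lambda|\le2m$, such that every measure $\nu$ on $B(c,r)$ with $|\nu|\le m$ satisfies $\|\nu-\lambda\|^2\le\theta m^2r$ for one of them. The norm is taken with center $c$.*

*Proof.* Let $t=\lceil C\theta^{-d/(d+1)}\rceil$ with $C$ large, and take an $(r/t^2)$-net of the ball with $t^{O(1)}$ points. List all differences of two measures, each a sum of at most $t$ atoms of mass $m/t$ on the net. It suffices to approximate a nonnegative $\nu$ by one such sum with squared error $O(m^2r\,t^{-1-1/d})$.

Remove portions of mass $m/t$ from $\nu$ as follows. Suppose the remaining mass lies in $[um/t,(u+1)m/t)$ for an integer $u\ge1$. Cover the ball by at most $u$ cubes of diameter $O(ru^{-1/d})$, and remove a portion from a heaviest cube. The diameters of the portions sum to $O(rt^{1-1/d})$.

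Replace each portion, independently, by an atom at a random point drawn from it. The errors have mean zero, so the expected squared norm of their sum is $O((m/t)^2rt^{1-1/d})$. Fix a choice attaining this bound. Dropping the leftover mass and moving the atoms to the net add an error of squared norm $O(m^2r/t^2)$. □

Our last lemma refines an approximate solution. As in the approximation scheme of [1], it guesses counts in cells and then optimizes a linear function in each cell.

**Lemma 3.9.** *Fix $\varepsilon>0$. Given a solution $S_0$, a point $c\in P$ and $s>0$, one can compute a list of solutions with the following property, using $n^{O(1)}$ operations (the exponent depends on $\varepsilon$ as well). For every solution $S$ such that $S-S_0$ is $s$-thin about $c$, some listed $S'$ satisfies*
$$F(S')\le F(S)+\varepsilon s,\qquad H(S'-S)^2\le\varepsilon s .$$

*Proof.* Use center $c$, and let $\eta>0$ be a constant which is small in terms of $\varepsilon$. Put $J=\lceil\log_2n\rceil$ and $r_j=4^{1-j}s$. Let $A_j=B(c,r_j)\setminus B(c,r_{j+1})$ for $0\le j<J$, and $A_J=B(c,r_J)$. An exchange $\nu$ at $S_0$ is *admissible* if it is supported in $B(c,r_0)$ and its restriction $\nu_j$ to $A_j$ satisfies $|\nu_j|\le2^j$ for all $j$. Every exchange which is $s$-thin about $c$ is admissible.

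Partition each $A_j$ into $q=q(\eta)$ cells of diameter at most $\eta r_j$. The *type* of an admissible $\nu$ records its total mass in each cell of each $A_j$, rounded down to a multiple of $\eta2^j/q$. There are $2^{O(J)}=n^{O(1)}$ types.

Let $\nu,\nu'$ have the same type. The function $x\mapsto\langle x,\nu_j-\nu_j'\rangle$ is $2^{j+2}$-Lipschitz. Moving the mass in each cell to one point of the cell shows that its absolute value is at most $6\eta2^jr_j=24\eta s2^{-j}$. Hence
$$|\psi_{\nu-\nu'}(x)-\psi_{\nu-\nu'}(y)|\le\sum_j\min\bigl(48\eta s2^{-j},\,2^{j+2}|x-y|\bigr)=O\bigl(\sqrt{\eta s|x-y|}\bigr).$$
So $H(\nu-\nu')^2\le\varepsilon s$. It remains to minimize $F(S_0+\nu)$ over each type, up to an error $\varepsilon s$.

Put $\theta=\eta J^{-1-1/(2d)}$ and $b=\lceil\log_2(1/\theta)\rceil$. Let $\mathcal N_j$ be the list of Lemma 3.8 for $m=2^j$ and $r=r_j$, so that $m^2r=4s$. For a choice of measures $\lambda_j\in\mathcal N_j$, with sum $\lambda$, define
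$$\Psi=\sum_{j}\Bigl[\varphi_{S_0}(\nu_j)+\sum_{i:\,|i-j|\le b}\bigl(\tfrac12\langle\lambda_i,\lambda_j\rangle-\langle\lambda_i,\nu_j\rangle\bigr)\Bigr].$$
Measures on $B(c,r_i)$ and $B(c,r_j)$ of total variations $O(2^i)$ and $O(2^j)$ have inner product $O(s2^{-|i-j|})$. So the omitted terms with $|i-j|>b$ sum to $O(J\theta s)$, and (1) gives
$$\Psi=F(S_0+\nu)-F(S_0)+\tfrac12\|\nu-\lambda\|^2+O(J\theta s).$$
For each admissible $\nu$ we can choose $\lambda_j$ with $\|\nu_j-\lambda_j\|^2\le4\theta s$. Using Cauchy–Schwarz for $|i-j|\le b$ and the preceding estimate otherwise, we then get $\|\nu-\lambda\|^2=O(Jb\theta s)$. Therefore a minimizer of $\Psi$, over all $\lambda_j$ and all $\nu$ of the given type, minimizes $F$ over that type up to
$$O(Jb\theta s)=O\bigl(s\,\eta\log(1/\eta)\bigr)\le\varepsilon s .$$

We minimize $\Psi$ by dynamic programming over $j$. A state consists of those $\lambda_i$ with $|i-j|\le b$, together with the total mass of $\nu_0+\dots+\nu_j$, which must end at zero. The number of choices for these $\lambda_i$ is
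$$\exp O\bigl(\theta^{-d/(d+1)}\log^2(1/\theta)\bigr)=\exp O\bigl(J^{(2d+1)/(2d+2)}\log^2(J+1)\bigr)=n^{O(1)}.$$
Given the $\lambda_i$, the $j$th bracket is affine in $\nu_j$. To minimize it for a given total mass of $\nu_j$, try all permitted numbers of additions and deletions in the $q$ cells, and select the points by sorting. □

## 4. Counting and Optimization

We first combine Lemmas 3.1–3.6 to describe all nearly optimal solutions.

**Theorem 4.1.** *For fixed $d$ and every $\tau>0$, the $\tau$-optimal solutions of any Compact Subset Problem can be partitioned into $n^{O(1)}$ classes such that, within each class, all differences $S'-S$ are $O(\tau)$-thin about a common point.*

*Proof.* By Lemma 3.1 it suffices to treat a family with one anchor $z$. It has frame $(n,z,r)$ for large $r$. Apply Lemma 3.5 repeatedly, stopping when $M<2$ or $M^2r\le C_0\tau$. In the first case the family has a single member, and in the second Lemma 3.6 applies. Each step produces $O(1)$ families, so it is enough to show that every branch has $O(\log n)$ steps.

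A branch has at most $\log_2n$ steps of kind (i). Call a step of kind (ii) *central* if it starts from a frame with $|c-z|\le4ar$. Consider the central steps of the branch at one value of $M$. Each of them, except possibly the last, gives a shell $r'\le|x-z|\le5ar$ in which two members differ in at least $M/16$ points. These members all belong to the first family of the branch with that value of $M$. Each step of kind (ii) divides the radius by at least $10a$, so alternate shells are separated as in Lemma 3.3. Thus there are $O(1)$ central steps for each $M$, and $O(\log n)$ in all.

To count the remaining steps, let $e=\max(4a,|c-z|/r)$. By (10), $e=O(n^2)$. A step of kind (i) divides $e$ by at most $a$, and a central step does not decrease it. Any other step has $|c'-z|\ge|c-z|/2$ and $r'\le r/(10a)$, so it at least doubles $e$. Hence there are $O(\log n)$ such steps. □

**Theorem 4.2.** *For fixed $d$, any Compact Subset Problem has $n^{O(1)}$ optimal solutions.*

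*Proof.* Apply Theorem 4.1 with $\tau$ sufficiently small. The difference of two members of a class is supported in a ball of radius $O(\tau)$, which contains at most one point of $P$. Being balanced, the difference is zero. □

The algorithm never constructs the classes of Theorem 4.1. Their existence is used only to keep its lists short.

**Theorem 4.3.** *For fixed $d$, there is a deterministic algorithm which finds all optimal solutions of any Compact Subset Problem using $n^{O(1)}$ arithmetic operations, comparisons and square roots. If the points are rational and the weights can be computed to $b$ bits in time polynomial in $b$ and the input size, then a list containing all optimal solutions can be computed in polynomial time on a Turing machine.*

*Proof.* By Lemma 3.7(i) there is a constant $C_1\ge1$ such that $H(S'-S)^2\le C_1\tau$ within each class of Theorem 4.1. We maintain a tolerance $\tau$ and a list of $n^{O(1)}$ solutions, all $\tau$-optimal, with the following property:

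*every optimal solution $S^*$ satisfies $H(S^*-S_0)\le4\sqrt{C_1\tau}$ for some listed $S_0$.*

Initially $\tau=n^2\operatorname{diam}P$, and the list consists of one set of $k$ points of least weight.

By Lemma 3.7(ii), $S^*-S_0$ is $s$-thin about some $c\in P$, where $s=C_2\tau$ for a constant $C_2\ge1$. In particular it is supported in $Q=P\cap B(c,4s)$. If no two points of $P$ are within distance $8s$, then $S^*=S_0$. In that case we stop and output the listed solutions of least cost.

Otherwise let $D$ be the largest distance in $P$ not exceeding $8s$, and put $\tau'=\min(\tau/2,4n^2D)$. From every listed $S_0$ and every $c\in P$ we generate *candidates*, so that each optimal $S^*$ has a candidate $S'$ with
$$F(S')\le F^*+\tau'/4,\qquad H(S'-S^*)^2\le\tau'/4. \tag{11}$$
If $\tau'=\tau/2$, apply Lemma 3.9 with $\varepsilon=1/(8C_2)$. If not, form $S'$ by replacing $S_0\cap Q$ with the $|S_0\cap Q|$ points of $Q$ at which $\varphi_{S_0}$ is least. The set $Q$ has diameter at most $D$. So for the pair $S_0,c$ belonging to $S^*$, equation (1) gives
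$$F(S')\le F(S_0)+\varphi_{S_0}(S^*-S_0)=F^*+\tfrac12\|S^*-S_0\|^2\le F^*+n^2D .$$
Also $\psi_{S'-S^*}$ is $n$-Lipschitz and has absolute value at most $nD/2$, so $H(S'-S^*)^2\le n^2D$. This proves (11).

Discard the candidates whose cost exceeds the least candidate cost by more than $\tau'/2$. Those satisfying (11) survive, and all survivors are $\frac34\tau'$-optimal. Choose greedily a maximal set of survivors whose pairwise differences have $H>2\sqrt{C_1\tau'}$. This is the new list, with tolerance $\tau'$. It has at most one member in each class of Theorem 4.1, so its size is bounded by the same polynomial in every round. By maximality and (11), each optimal $S^*$ has a listed $S_0$ with $H(S^*-S_0)\le3\sqrt{C_1\tau'}$.

Each round at least halves the tolerance. It also leaves the tolerance in the interval $[D/(16C_2),\,4n^2D]$ for one of the $\binom n2$ distances $D$. So there are $O(n^2\log n)$ rounds, each using $n^{O(1)}$ operations.

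For the Turing machine version, use rational constants, cells and nets. Replace $D$ and $\operatorname{diam}P$ by rational upper bounds within a factor of $2$. All geometric tests are then rational comparisons of polynomial length. The inequalities above leave room for an error of $\tau'/100$ in each value of $F$, $\Psi$ and $\varphi_{S_0}(\nu)$, and of $\sqrt{\tau'}/100$ in each value of $H$. The initial choice has similar room. Since $\log(1/\tau')$ is polynomially bounded, polynomially many bits suffice to compute the final list. □

Evaluating the members of that list also gives, on a Turing machine, a solution of cost at most $F^*+2^{-b}$ in time polynomial in $b$ and the input size.

**Corollary 4.4.** *For $n$ points in Euclidean space of fixed dimension, the following can be found with $n^{O(1)}$ arithmetic operations, comparisons and square roots: a $k$-subset of minimum average pairwise distance, for any given $k\ge2$; a maximum bisection; and a maximum cut, or optimal min-sum 2-clustering, among the partitions $(S,P\setminus S)$ with $|S|$ in any prescribed nonempty set.*

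*Proof.* Apply Theorem 4.3 with $w=0$, or with the weights of Example 2.1 and each permitted value of $k$. The values $k=0$ and $k=n$ are trivial. □
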